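\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\tg}{\tilde{\mathbf{g}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
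\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\title[Horizon topology in weighted and vacuum spacetimes]{The horizon topology theorem and its converse in weighted and vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the manifolds that occur as apparent horizons of asymptotically flat initial data under the $m$-Bakry--\'Emery dominant energy condition, for every spacetime dimension $n\ge 4$ and every synthetic dimension $m$. If $m\notin(2-n,0)$, an outermost marginally $f$-trapped surface admits positive scalar curvature, with no condition on the weight $f$ and no exceptional case. Our main result is the converse: every bounding manifold that admits positive scalar curvature is the apparent horizon of complete, asymptotically flat, vacuum initial data. Thus the unweighted theorem of Hawking, Galloway, and Schoen is sharp as well. If $2-n<m<0$, every bounding manifold occurs and the weighted Penrose singularity theorem fails.
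\end{abstract}

\maketitle

\section{Introduction}\label{section1}

\noindent Hawking \cite{Hawking} showed that the dominant energy condition restricts the topology of black holes in four spacetime dimensions. Galloway and Schoen \cite{GS} found the form that this restriction takes in all dimensions. With a borderline case settled by Galloway \cite{Galloway08,Galloway18}, it states that an outermost marginally outer trapped surface admits a metric of positive scalar curvature. An apparent horizon also bounds a compact region, and one may ask whether there are any further restrictions.

So far, special families of manifolds have been realized. These include unions of spheres \cite{CM}, the black ring \cite{ER}, and lens spaces supported by Kaluza--Klein matter \cite{KR}. Dahl and Larsson \cite{DL}, following work of Schwartz \cite{Schwartz}, realized the unit normal bundle of any compact submanifold of Euclidean space of codimension at least three. They asked whether every bounding manifold that admits positive scalar curvature occurs in time-symmetric data. It is also known that every punctured closed manifold carries asymptotically flat vacuum data \cite{IMP}, but that construction does not prescribe the horizon.

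The same questions arise in a \emph{weighted spacetime} $(M,\bg,f)$, where $f\in C^\infty(M)$ and $\dim M=n$. For $m\in({\mathbb R}\setminus\{0\})\cup\{\infty\}$, with $1/\infty:=0$, set
\begin{equation}\label{eq1.1}
\begin{split}
\ric^{f,m}&:=\ric+\hess f-\frac1m\,df\otimes df,\qquad
R^{f,m}:=R+2\Box f-\Big(1+\frac1m\Big)|df|^2,\\
G^{f,m}&:=\ric^{f,m}-\frac12R^{f,m}\bg .
\end{split}
\end{equation}
The \emph{$m$-Bakry--\'Emery dominant energy condition} of Ling, Ohanyan, and Woolgar \cite{LOW} requires that $G^{f,m}(u,u')\ge0$ for all future-causal $u,u'$. The expansion $\theta$ of a surface along its outward null normal $\ell$ is replaced by $\theta_f:=\theta-\nabla_\ell f$, and the surface is \emph{marginally $f$-trapped} if $\theta_f=0$.

Building on \cite{RW}, those authors study an outermost marginally $f$-trapped surface $\Sigma$ for $m\in(0,\infty]$, under the extra hypothesis that $\nabla_\ell f=0$ on $\Sigma$. They prove \cite[Theorem 1.2]{LOW} that some metric and weight on $\Sigma$ have positive $m$-Bakry--\'Emery scalar curvature, apart from an exceptional case. They pass to ordinary scalar curvature for small $m$, and they leave rigidity open. We begin by removing these limitations. The terminology is recalled in Section \ref{section2.1}.

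\begin{theorem}\label{theorem1.1}
Let $n\ge4$ and $m\in(-\infty,2-n]\cup(0,\infty]$. Let $\Sigma$ be a closed connected marginally $f$-trapped surface in a spacelike hypersurface of a weighted spacetime that obeys the $m$-Bakry--\'Emery dominant energy condition.
\begin{itemize}
\item[i)] If $\Sigma$ is outermost, then it admits a metric of positive scalar curvature.
\item[ii)] If $\Sigma$ is weakly outermost and admits no such metric, then an outer neighbourhood of $\Sigma$ is foliated by stable marginally $f$-trapped surfaces.
\item[iii)] If $\Sigma$ is stable and admits no such metric, and $m\ne2-n$, then $\Sigma$ is Ricci-flat, its outward null second fundamental form vanishes, $f|_\Sigma$ is constant, and $\nabla_\ell f|_\Sigma=0$.
\end{itemize}
\end{theorem}

The proof is a short reduction to \cite{GS,Galloway18} by means of the metric $e^{-2f/(n-2)}\bg$, the Einstein frame of scalar-tensor gravity. This metric is applied to the weighted null energy condition in \cite{WW,LOW}. Its Riemannian counterpart is applied to weighted mass inequalities by Law, Lopez, and Santiago \cite{LLS} and by McCormick \cite{McCormick}.

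Most of our work goes into the converse, for which we use the following notion. A \emph{domain} is a smooth submanifold with boundary of codimension zero, not necessarily connected.

\begin{definition}\label{definition1.2}
A compact domain $\Omega$ in a spacelike hypersurface $V$ is the \emph{$f$-trapped region} of $V$ if $\theta_f=0$ on $\partial\Omega$, and $\Omega$ contains every compact domain on whose boundary $\theta_f\le0$. Then $\partial\Omega$ is the \emph{apparent horizon}. When $f$ is constant we call $\Omega$ the \emph{trapped region}.
\end{definition}

Notice that $V\setminus\Omega$ can have no bounded component, since such a component could be added to $\Omega$. If $V$ has one end, $V\setminus\Omega$ is therefore connected. Our main theorem says that this and Theorem \ref{theorem1.1} are the only constraints on the pair $(V,\Omega)$, even in vacuum.

\begin{theorem}[Converse of the horizon topology theorem]\label{theorem1.3}
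Let $n\ge4$, and let $V$ be a closed connected $(n-1)$-manifold with one point removed. Let $\Omega\subset V$ be a nonempty compact domain such that $V\setminus\Omega$ is connected, and put $\Sigma=\partial\Omega$.
\begin{itemize}
\item[i)] If $\Sigma$ admits a metric of positive scalar curvature, then $V$ carries smooth, complete, asymptotically flat \emph{vacuum} initial data whose trapped region is $\Omega$.
\item[ii)] If $2-n<m<0$, then, with no condition on $\Sigma$, there is a weighted spacetime with $G^{f,m}=0$ in which $V$ is a complete asymptotically flat Cauchy surface, $f|_V=0$, and the $f$-trapped region of $V$ is $\Omega$.
\end{itemize}
In both cases $\Sigma$ is strictly stable, and its area can be made arbitrarily large while the ADM energy stays bounded.
\end{theorem}

A vacuum spacetime with $f=0$ has $G^{f,m}=0$ for every $m$, so we obtain a classification.

\begin{corollary}\label{corollary1.4}
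Let $n\ge4$ and let $\Sigma$ be a nonempty closed $(n-2)$-manifold. Consider complete, one-ended, asymptotically flat hypersurfaces in weighted spacetimes that obey the $m$-Bakry--\'Emery dominant energy condition.
\begin{itemize}
\item[i)] For $m\in(-\infty,2-n]\cup(0,\infty]$, $\Sigma$ occurs as an apparent horizon if and only if it bounds a compact manifold and admits a metric of positive scalar curvature. The same criterion holds for unweighted spacetimes obeying the dominant energy condition, and for vacuum spacetimes.
\item[ii)] For $m\in(2-n,0)$, $\Sigma$ occurs if and only if it bounds a compact manifold.
\end{itemize}
\end{corollary}

For example, every closed $3$-manifold bounds. Hence every connected sum of spherical space forms and copies of ${\mathbb S}^1\times{\mathbb S}^2$, and in particular the Poincar\'e homology sphere, is an apparent horizon of vacuum data with $n=5$. Milnor's exotic $7$-spheres occur with $n=9$.

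The interval $(2-n,0)$ is also the one omitted from the weighted Penrose singularity theorem \cite[Theorem 1.1]{LOW}. An elementary example shows that it has to be omitted.

\begin{proposition}\label{proposition1.5}
For $n\ge3$ and $2-n<m<0$, there is a globally hyperbolic weighted spacetime with Cauchy surface ${\mathbb R}^{n-1}$ and bounded $f$ which obeys the $m$-Bakry--\'Emery dominant energy condition, contains a closed future $f$-trapped surface, and is geodesically complete.
\end{proposition}

\begin{remark}\label{remark1.6}
Theorem \ref{theorem1.3} answers the question of Dahl and Larsson for general initial data. It does not answer their time-symmetric question, and it makes no claim about stationary black holes. Our data contain past-trapped surfaces outside $\Omega$.
\end{remark}

Something of this kind is unavoidable when the exterior is arbitrary. For $4\le n\le8$, Andersson, Dahl, Galloway, and Pollack \cite{ADGP} show that if the exterior of a strictly stable horizon contains neither marginally outer nor marginally inner trapped surfaces, then its one-point compactification admits positive scalar curvature.

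\begin{remark}\label{remark1.7}
By the last sentence of Theorem \ref{theorem1.3}, the Penrose inequality stated with the area of the apparent horizon itself fails by an arbitrarily large factor for vacuum data on ${\mathbb R}^3$. Ben-Dov \cite{BenDov} proved this for data containing dust. The usual formulation, with the least area needed to enclose the horizon, is not affected.
\end{remark}

We prove Theorem \ref{theorem1.3} in two stages. First we build data containing dust. The topology of the exterior is placed in a region that expands so quickly that no weakly outer trapped domain can reach it, and this region is joined by Schwarzschild-type necks to $\Sigma$ and to infinity. The sequence of regions is that of the spherically symmetric example in \cite{BenDov}. That a large umbilic second fundamental form yields the dominant energy condition on any compact manifold is an old observation; see Witt \cite{Witt}.

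Next we trade the dust for short gravitational waves. That such waves imitate matter is well known \cite{Burnett,HL}, and Touati \cite{Touati} has constructed high-frequency vacuum data close to small null dust data. Our data are large, and we need pointwise control of the null expansion of every hypersurface. We obtain it by letting only the second fundamental form oscillate. Waves carrying the energy of the dust then cancel at most a fraction close to $\sqrt{(n-1)/(2n-4)}$ of the expansion, and this number is less than $1$ for $n\ge4$.

Section \ref{section2} fixes terminology and proves Theorem \ref{theorem1.1}. We build the model data in Section \ref{section3} and remove the dust in Section \ref{section4}. In Section \ref{section5} we locate the trapped region and prove Theorem \ref{theorem1.3} and Corollary \ref{corollary1.4}. Section \ref{section6} treats Proposition \ref{proposition1.5}. The conformal transformation formulas are collected in Appendix \ref{appendixA}.

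\section{Weighted marginally trapped surfaces}\label{section2}

\subsection{Definitions}\label{section2.1}
Let $V$ be a spacelike hypersurface of dimension $d:=n-1$, with future unit normal $w$, induced metric $g$, and second fundamental form $K$. Put $\pi:=K-(\tr K)g$. The energy and momentum densities are given by
\begin{equation}\label{eq2.1}
2\mu=R_g-|K|^2+(\tr K)^2=R_g-Q_g(\pi),\qquad J=\divergence\pi,
\end{equation}
where $Q_g(\pi):=|\pi|^2-\frac1{d-1}(\tr\pi)^2$. The data are \emph{vacuum} if $\mu=0$ and $J=0$. They are \emph{asymptotically flat} if, in Cartesian coordinates on the end, $\partial^l(g_{ab}-\delta_{ab})=O(|x|^{-q-l})$ and $\partial^lK_{ab}=O(|x|^{-q-1-l})$ for all $l\ge0$ and some $q>(d-2)/2$.

Let $\Sigma\subset V$ be a closed two-sided hypersurface with outward unit normal $\nu$ and mean curvature $H=\divergence_\Sigma\nu$. Its expansion along $\ell=w+\nu$ is $\theta=H+\tr_\Sigma K$. Suppose that $\theta_f=0$ on $\Sigma$. We call $\Sigma$ \emph{weakly outermost} if no surface outside of and homologous to it has $\theta_f<0$, and \emph{outermost} if in addition none has $\theta_f\equiv0$. We call it \emph{stable} if the first variation of $\theta_f$ along $\varphi\nu$ is nonnegative for some function $\varphi>0$, and \emph{strictly stable} if it is positive for some such $\varphi$. See \cite{AMS} for the equivalent spectral conditions.

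We will use two results about the unweighted case.

\begin{theorem}\label{theorem2.1}
Let $\Sigma$ be a closed connected surface with $\theta=0$ in a spacelike hypersurface of a spacetime of dimension $n\ge4$ obeying the dominant energy condition. Suppose that $\Sigma$ admits no metric of positive scalar curvature.
\begin{itemize}
\item[a)] \emph{(Galloway--Schoen \cite{GS})} If $\Sigma$ is stable, then it is Ricci-flat, its outward null second fundamental form vanishes, and the Einstein tensor satisfies $G(w,\ell)=0$ on $\Sigma$.
\item[b)] \emph{(Galloway \cite{Galloway18})} If $\Sigma$ is weakly outermost, then it has an outer neighbourhood $[0,\epsilon)\times\Sigma$ in which each slice $\{t\}\times\Sigma$ has $\theta=0$.
\end{itemize}
\end{theorem}

\subsection{The proof of Theorem \ref{theorem1.1}}\label{section2.2}
Define
\begin{equation}\label{eq2.2}
\tg:=e^{-2f/(n-2)}\bg,\qquad T_f:=df\otimes df-\frac12|df|^2_{\bg}\,\bg,\qquad c:=\frac1m+\frac1{n-2}.
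\end{equation}
The tensor $T_f$ is the stress-energy tensor of a free scalar field. It obeys the dominant energy condition and is unchanged when $\bg$ is replaced by $\tg$. We have $c<0$ exactly when $2-n<m<0$, and $c=0$ exactly when $m=2-n$. By Appendix \ref{appendixA}, the Einstein tensor and null expansions of $\tg$ are
\begin{equation}\label{eq2.3}
\tilde G=G^{f,m}+c\,T_f,\qquad \tilde\theta=e^{f/(n-2)}\theta_f .
\end{equation}

\begin{proof}[Proof of Theorem \ref{theorem1.1}]
Since $c\ge0$, the metric $\tg$ obeys the dominant energy condition. By \eqref{eq2.3}, $\tilde\theta=0$ on $\Sigma$, and each notion in Section \ref{section2.1} holds for $(\bg,f)$ exactly when its unweighted version holds for $\tg$. Theorem \ref{theorem2.1}(b) now gives the foliation in (ii). Its leaves are stable, because $\theta_f$ has zero variation along the foliation. An outermost surface has no such foliation, which proves (i).

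In case (iii) we have $c>0$. Let $Df$ be the gradient of $f|_\Sigma$. Theorem \ref{theorem2.1}(a) gives
\begin{equation}\label{eq2.4}
0=\tilde G(w,\ell)=G^{f,m}(w,\ell)+\frac c2\left[(\nabla_\ell f)^2+|Df|^2\right].
\end{equation}
All terms on the right are nonnegative, so $\nabla_\ell f=0$ and $Df=0$. Then the first and the outward null second fundamental forms of $\Sigma$ for $\bg$ are constant multiples of those for $\tg$, and the other claims follow from Theorem \ref{theorem2.1}(a).
\end{proof}

\section{Model initial data}\label{section3}

\noindent In Sections \ref{section3}--\ref{section5}, $V$, $\Omega$, and $\Sigma$ are as in Theorem \ref{theorem1.3}, and $d=n-1\ge3$. We treat the two cases of that theorem together.

\subsection{Warped product data}\label{section3.1}
Let $h$ be a metric on a closed $(d-1)$-manifold. Given functions $\psi(r)>0$ and $\beta(r)$, consider
\begin{equation}\label{eq3.1}
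g=\psi^{-2}dr^2+r^2h,\qquad K=\beta'\psi^{-2}dr^2+r\beta\,h,\qquad F:=r^{d-2}\left(1-\psi^2+\beta^2\right).
\end{equation}

\begin{lemma}\label{lemma3.1}
The data \eqref{eq3.1} have $J=0$ and
\begin{equation}\label{eq3.2}
2\mu=\frac{R_h-(d-1)(d-2)}{r^2}+\frac{(d-1)F'}{r^{d-1}} .
\end{equation}
With respect to the normal $\pm\psi\partial_r$, the level sets of $r$ have $\theta=(d-1)(\beta\pm\psi)/r$.
\end{lemma}

\begin{proof}
The eigenvalues of $K$ are $\beta'$ in the radial direction and $\beta/r$ in the others. The level sets are umbilic, with mean curvature $\pm(d-1)\psi/r$, which gives $\theta$. The tangential part of $J$ vanishes because the eigenvalues depend only on $r$. Its radial part is $(d-1)\psi\left[(\beta'-\beta/r)/r-(\beta/r)'\right]=0$. Finally, \eqref{eq3.2} is the sum of
\begin{equation*}
\begin{split}
R_g&=\frac{R_h-(d-1)(d-2)\psi^2}{r^2}-\frac{2(d-1)\psi\psi'}{r},\\
(\tr K)^2-|K|^2&=\frac{(d-1)(d-2)\beta^2}{r^2}+\frac{2(d-1)\beta\beta'}{r}.\qedhere
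\end{split}
\end{equation*}
\end{proof}

Observe that $K=\lambda g$ wherever $\psi=1$ and $\beta=\lambda r$ for a constant $\lambda$.

\subsection{Assembling the model}\label{section3.2}
Choose a neighbourhood $\cE$ of infinity and a two-sided collar $\cN$ of $\Sigma$, disjoint from each other. The rest of $V$ consists of a compact connected piece $W$ outside $\Omega$ and a compact piece $W'$ inside $\Omega$. We write
\begin{equation}\label{eq3.3}
\cE=[1,\infty)\times{\mathbb S}^{d-1},\qquad \cN=[1,r_0+3]\times\Sigma,\qquad \Omega=W'\cup\big([r_0,r_0+3]\times\Sigma\big),
\end{equation}
where $r_0$ is chosen below. The first coordinate on both $\cE$ and $\cN$ is called $r$, and both are attached to $W$ along $r=1$. Thus $r$ increases outwards on $\cE$ and \emph{inwards} on $\cN$. Let $W_s$ be the union of $W$ with the parts of $\cE$ and $\cN$ where $r\le s$.

We now define data $(g,K)$, an auxiliary function $B$, and the function
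\begin{equation}\label{eq3.4}
\rho:=2\mu+B^2 .
\end{equation}

\emph{The cross-sections.} On ${\mathbb S}^{d-1}$ let $h$ be the unit round metric. In case (i) of Theorem \ref{theorem1.3}, choose $h$ on $\Sigma$ with $R_h=(d-1)(d-2)$. This is possible by uniformization or by the solution of the Yamabe problem \cite{LP}, applied to each component. In this case set $B=0$ on $V$. In case (ii), scale any metric on $\Sigma$ so that $R_h<(d-1)(d-2)$. Set $B=r^{-1}\sqrt{(d-1)(d-2)-R_h}$ on $\cN$ and $B=0$ on $\cE$, and extend $B$ smoothly over $W$ and, once $r_0$ is fixed, over $W'$. In either case, data of the form \eqref{eq3.1} on $\cE$ or $\cN$ satisfy
\begin{equation}\label{eq3.5}
\rho=(d-1)r^{1-d}F'.
\end{equation}

\emph{The core.} Set $g=dr^2+r^2h$ on $W_3\setminus W$, and extend it to any smooth metric on $W_3$. Choose $\delta\in(0,1)$ smaller than the injectivity radius at every point of $W_2$. The geodesic spheres of radius $\delta$ centred in $W_2$ lie in $W_3$ and have uniformly bounded second fundamental forms. Let $C_1$ bound the absolute values of their mean curvatures, and let $C_0=\max_{W_3}|R_g+B^2|$. Since $d\ge3$, we have $(d-1)^2>d(d-1)/2$. We can therefore fix $\lambda\ge2^d$ with $d(d-1)\lambda^2>C_0$ and
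\begin{equation}\label{eq3.6}
(d-1)\lambda-\sqrt{\tfrac12\left(d(d-1)\lambda^2+C_0\right)}\ \ge\ C_1+1 .
\end{equation}
Set $K=\lambda g$ on $W_3$. There $J=0$ and $\rho=R_g+B^2+d(d-1)\lambda^2$, so that
\begin{equation}\label{eq3.7}
\rho>0\quad\text{and}\quad(d-1)\lambda-\sqrt{\rho/2}\ge C_1+1\qquad\text{on }W_3.
\end{equation}

\emph{The end.} Define $r_1>16$ by $r_1^{d-2}=4^d\lambda^2$. On $\cE$ choose a smooth nondecreasing $F$ equal to $\lambda^2r^d$ on $[1,3]$ and to $r_1^{d-2}$ on $[4,\infty)$. Let $0\le\chi(r)\le1$ be smooth, equal to $1$ for $r\le2r_1$ and to $0$ for $r\ge3r_1$. Use \eqref{eq3.1} with
\begin{equation}\label{eq3.8}
\beta=\chi\sqrt{Fr^{2-d}},\qquad\psi=\sqrt{1-(1-\chi^2)Fr^{2-d}} .
\end{equation}
Then $\psi^2\ge1/2$. For $r\ge3r_1$ we have $K=0$, and $g$ is the spatial Schwarzschild metric of mass $r_1^{d-2}/2$.

\emph{The neck and the interior.} Choose any $r_0\ge r_1$. Set $g=dr^2+r^2h$ on all of $\cN$ and extend it smoothly over $W'$. Set $K=\lambda'g$ on $W'$, with $\lambda'\ge1$ so large that $\rho>0$ there. On $\cN$ choose a smooth nondecreasing $F$ with
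\begin{equation}\label{eq3.9}
F=\lambda^2r^d\ \text{ on }[1,3],\quad F=r_0^{d-2}\ \text{ on }[4,r_0+1],\quad F=(\lambda')^2r^d\ \text{ on }[r_0+2,r_0+3],
\end{equation}
and use \eqref{eq3.1} with $\psi=1$ and $\beta=\sqrt{Fr^{2-d}}$.

The pieces fit together smoothly, since $K$ is the same constant multiple of $g$ on both sides of each junction.

\begin{lemma}\label{lemma3.2}
The model $(V,g,K)$ is complete and asymptotically flat, and has the following properties.
\begin{itemize}
\item[a)] $J=0$ and $\rho\ge0$. The functions $B$ and $\rho$ and the tensor $K$ have compact support. The support $Z$ of $\rho$ misses $\cE\cap\{r>4\}$ and $\cN\cap\{4<r<r_0+1\}$.
\item[b)] The level sets of $r$ in $\cE$ have $\theta\ge1/r$ with respect to the outward normal.
\item[c)] The level sets of $r$ in $\cN$ have $\theta>0$ for $1\le r<r_0$, with respect to the outward normal $-\partial_r$. At $r=r_0$ we have $\theta=0$ and $-\partial_r\theta=c_0:=(d-1)(d-2)/(2r_0^2)>0$.
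\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from Lemma \ref{lemma3.1} and \eqref{eq3.5}. In (c) we have $\theta=(d-1)(\beta-1)/r$. On $[1,3]$, $\beta=\lambda r>1$. On $[3,4]$, $\beta^2\ge\lambda^23^d4^{2-d}>1$. On $[4,r_0+1]$, $\beta=(r_0/r)^{(d-2)/2}$.
\end{proof}

\section{Replacing the dust by gravitational waves}\label{section4}

\noindent Fix $p>d$ and $q\in\left(\frac{d-2}2,d-2\right)$. We use the weighted spaces $W^{l,p}_{-q}$, $L^p_{-q}$, and $C^l_{-q}$ with the conventions of \cite{Bartnik}, in which the subscript is the order of growth at infinity. Unlabelled norms and operators refer to $g$.

\subsection{Oscillating tracefree tensors}\label{section4.1}

\begin{lemma}\label{lemma4.1}
There are smooth tracefree symmetric $2$-tensors $\sigma_j$, supported in $Z$, such that as $j\to\infty$:
\begin{itemize}
\item[a)] $|\sigma_j(\nu,\nu)|\le\sqrt{\rho/2}+1/j$ for every unit vector $\nu$;
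\item[b)] $\divergence\sigma_j\to0$ and $\langle\sigma_j,\pi\rangle\to0$ uniformly on $V$, and $\sigma_j(\partial_r,\cdot)\to0$ uniformly on $\cE\cup\cN$;
\item[c)] $|\sigma_j|^2\to\rho$ in $L^p$, and $\sigma_j\to0$ weakly-$*$ in $L^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Up to a set of measure zero, $\{\rho>0\}$ is a union $U$ of finitely many disjoint open sets, each lying in a small coordinate ball and in the interior of one of $W$, $W'$, $\cE$, $\cN$. On each of them choose a function $\xi$ with $d\xi\ne0$, taking $\xi=r$ in $\cE$ and $\cN$. Choose also orthonormal $1$-forms $e^1,e^2$ orthogonal to $d\xi$, which is possible because $d\ge3$. On the plane dual to $e^1,e^2$, the tensor $\pi$ is a multiple of $g$.

Fix $j$. Take $\eta\in C^\infty_c(U)$ with $0\le\eta\le1$ and $\|(1-\eta^2)\rho\|_{L^p}\le1/j$, and define the complex tensor
\begin{equation}\label{eq4.1}
\Theta:=\eta\sqrt{\rho/2}\ (e^1+ie^2)\otimes(e^1+ie^2).
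\end{equation}
It is smooth and tracefree, with $\Theta(\nabla\xi,\cdot)=0$ and $\langle\Theta,\pi\rangle=0$. For every real $t$, the tensor $\re(e^{it}\Theta)$ has eigenvalues $\pm\eta\sqrt{\rho/2}$ and $0$, and its squared norm is $\eta^2\rho$.

Let $e^0=d\xi/|d\xi|$ and write $\divergence\Theta=\alpha_0e^0+\alpha$ with $\alpha\perp e^0$. The tensor
\begin{equation*}
\Theta':=|d\xi|^{-1}\left[e^0\otimes\alpha+\alpha\otimes e^0+\alpha_0\left(e^0\otimes e^0-e^1\otimes e^1\right)\right]
\end{equation*}
is tracefree, and $\Theta'(\nabla\xi,\cdot)=\divergence\Theta$. For $\Lambda>0$ put
\begin{equation}\label{eq4.2}
\sigma:=\re\left[e^{i\Lambda\xi}\left(\Theta+\frac i\Lambda\Theta'\right)\right],\qquad\text{so that}\qquad
\divergence\sigma=\re\left[\frac i\Lambda e^{i\Lambda\xi}\divergence\Theta'\right].
\end{equation}
As $\Lambda\to\infty$ with $\eta$ fixed, both $\divergence\sigma$ and $\sigma-\re(e^{i\Lambda\xi}\Theta)$ tend uniformly to zero. Since $d\xi\ne0$, integration by parts shows that the integral of $\sigma$ against any smooth tensor tends to zero.

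Fix a sequence of smooth tensors that is dense in $L^1(Z)$. Let $\sigma_j$ be \eqref{eq4.2}, with $\Lambda$ so large that both uniform errors, and the integrals against the first $j$ of these tensors, are at most $1/j$. Then (a)--(c) hold.
\end{proof}

\subsection{Solving the constraints}\label{section4.2}
The data $(g,K+\sigma_j)$ nearly satisfy $2\mu=-B^2$ and $J=0$. We now correct them. Our treatment of the cokernel follows the method of Corvino and Schoen \cite{CS}. An additional argument is needed because $\sigma_j$ is not small.

\begin{proposition}\label{proposition4.2}
For all large $j$ there are smooth, complete, asymptotically flat data $(g_j,K_j)$ on $V$, and smooth functions $v_j$, with
\begin{equation}\label{eq4.3}
2\mu_j=-e^{-2v_j}B^2,\qquad J_j=0,
\end{equation}
such that as $j\to\infty$:
\begin{itemize}
\item[a)] $g_j-g\to0$ in $C^1_{-q}$ and $K_j-K-\sigma_j\to0$ in $C^0_{-q-1}$;
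\item[b)] $(g_j,K_j)\to(g,K)$ smoothly on compact subsets of $V\setminus Z$;
\item[c)] the ADM energy of $g_j$ tends to $r_1^{d-2}/2$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: The equations.}
Let $\cX$ be the space of pairs $(v,Y)$, a function and a vector field, of class $W^{2,p}_{-q}$. Let $\cY$ be the space of pairs, a function and a $1$-form, of class $L^p_{-q-2}$. Let $\cF$ be the space of pairs $(k,\omega)$ of smooth symmetric $2$-tensors with compact support in $\cE_*:=\cE\cap\{r>3r_1\}$. For $z=(v,Y,k,\omega)$ with $k$ small, put
\begin{equation*}
\gamma=g+k,\qquad \cL_\gamma Y=\pounds_Y\gamma-(\divergence_\gamma Y)\gamma,\qquad\Pi=\pi+\cL_\gamma Y+\omega .
\end{equation*}
The Ricci identity gives $\divergence_\gamma\cL_\gamma Y=\Delta_\gamma Y+\ric_\gamma(Y)$. We seek data of the form
\begin{equation}\label{eq4.4}
\hat g=e^{2v}\gamma,\qquad\hat\pi=e^{(2-d)v}(\Pi+\sigma_j),\qquad \hat K=\hat\pi-\frac{\tr_{\hat g}\hat\pi}{d-1}\,\hat g .
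\end{equation}
Define $\Phi=(\Phi^1,\Phi^2)$ by
\begin{equation}\label{eq4.5}
\begin{split}
\Phi^1(z)&=R_\gamma+B^2-2(d-1)\Delta_\gamma v-(d-1)(d-2)|dv|_\gamma^2-e^{-2(d-1)v}\left(Q_\gamma(\Pi)+\rho\right),\\
\Phi^2(z)&=\divergence_\gamma\Pi-(\tr_\gamma\Pi)\,dv .
\end{split}
\end{equation}
Then $\Phi(0)=0$ by \eqref{eq3.4}. The tensor $\sigma_j$ is tracefree, and $k$ and $\omega$ vanish near its support. By \eqref{eqA.3}, the pair $(2e^{2v}\hat\mu+B^2,\,e^{dv}\hat J)$ therefore equals
\begin{equation}\label{eq4.6}
\Phi_j(z):=\Phi(z)+\left(-e^{-2(d-1)v}\left(\epsilon_j+2\langle\sigma_j,\cL_gY\rangle\right),\ \divergence\sigma_j\right),
\end{equation}
where $\epsilon_j:=|\sigma_j|^2-\rho+2\langle\sigma_j,\pi\rangle$. We must solve $\Phi_j(z)=0$. By Lemma \ref{lemma4.1}, $\epsilon_j\to0$ in $L^p$ and $\Phi_j(0)\to0$ in $\cY$.

\emph{Step 2: The linearization of $\Phi$ is surjective.}
Let $L$ be the linearization of $\Phi$ at $0$. Its restriction to $\cX$ is
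\begin{equation}\label{eq4.7}
(v,Y)\mapsto\big(-2(d-1)\Delta v,\ \Delta Y+\ric(Y)\big)
\end{equation}
plus terms of order at most one with smooth, compactly supported coefficients. Since $0<q<d-2$, this restriction is a Fredholm operator $\cX\to\cY$ \cite{Bartnik,LM}. Hence $L(\cX\oplus\cF)$ is closed and has finite codimension.

Suppose that $\Xi=(N,X)\in\cY^*=L^{p'}_{q+2-d}$ annihilates $L(\cX\oplus\cF)$, where $1/p+1/p'=1$. Testing with $\cX$ shows that $\Xi$ solves the adjoint elliptic system, whose principal part is diagonal and consists of multiples of $\Delta$. So $\Xi$ is smooth, and locally on $V$
\begin{equation}\label{eq4.8}
|\Delta\Xi|\le C\left(|\Xi|+|\nabla\Xi|\right).
\end{equation}
On $\cE_*$ the system reads $\Delta N=0$, $\Delta X+\ric(X)=0$. Interior estimates on rescaled annuli give $|\Xi|+r|\nabla\Xi|=O(r^{q+2-d})$, which tends to zero at infinity.

On $\cF$ we have $L(k,\omega)=(DR_g(k),\divergence\omega)$. Testing with $\cF$ thus gives
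\begin{equation*}
\hess N-(\Delta N)g-N\ric=0,\qquad\pounds_Xg=0\qquad\text{on }\cE_* .
\end{equation*}
Now $\Delta N=0$, the second derivatives of a Killing field are given by the curvature applied to the field, and the curvature is $O(r^{-d})$. Hence $|\nabla^2\Xi|\le Cr^{-d}|\Xi|$. Integrating twice along radial geodesics from infinity, we get
\begin{equation*}
\sup_{r\ge s}|\Xi|\le Cs^{2-d}\sup_{r\ge s}|\Xi| ,
\end{equation*}
so $\Xi$ vanishes for large $r$. Aronszajn's theorem \cite{Aronszajn} says that a solution of \eqref{eq4.8} on a connected manifold which vanishes on an open set vanishes identically. Thus $\Xi=0$.

It follows that $L(\cX\oplus\cF_0)=\cY$ for some finite-dimensional $\cF_0\subset\cF$. From now on $z\in\cX\oplus\cF_0$. On this Banach space $L$ has finite-dimensional kernel, and so it has a bounded right inverse $P$.

\emph{Step 3: Uniform right inverses.}
By \eqref{eq4.6}, $D\Phi_j(0)=L+\cA_j+\cB_j$, where
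\begin{equation*}
\cA_jz=\big(2(d-1)\epsilon_jv,\,0\big),\qquad\cB_jz=\big(-2\langle\sigma_j,\cL_gY\rangle,\,0\big).
\end{equation*}
Because $\cX$ embeds in $C^0$, we have $\|\cA_j\|\to0$. The operators $\cB_j$ need not be small, but they obey $\|\cB_jz\|\le C\|\cL_gY\|_{C^0(Z)}$ with $C$ independent of $j$. We claim that
\begin{equation}\label{eq4.9}
\left\|(\cB_jP)^2\right\|\to0 .
\end{equation}
Let $y_j$ be a bounded sequence in $\cY$. Since $p>d$, the map $z\mapsto\cL_gY|_Z\in C^0(Z)$ is compact. Thus any subsequence has a further subsequence along which the images of $Py_j$ under this map converge uniformly. As $\sigma_j\to0$ weakly-$*$, it follows that $\cB_jPy_j\to0$ weakly in $\cY$. Then $P\cB_jPy_j\to0$ weakly, and by compactness its image in $C^0(Z)$ tends to zero in norm. Hence $\cB_jP\cB_jPy_j\to0$ in norm, which proves \eqref{eq4.9}.

For large $j$, the operator $I+\cB_jP$ therefore has the uniformly bounded inverse $(I-\cB_jP)\left(I-(\cB_jP)^2\right)^{-1}$. So $I+\cA_jP+\cB_jP$ also has a uniformly bounded inverse, and
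\begin{equation*}
P_j:=P\left(I+\cA_jP+\cB_jP\right)^{-1}
\end{equation*}
is a uniformly bounded right inverse of $D\Phi_j(0)$.

\emph{Step 4: The nonlinear problem.}
Since $W^{2,p}_{-q}\subset C^1_{-q}$, the map $\Phi$ is smooth from a neighbourhood of $0$ into $\cY$. The $\sigma_j$ are uniformly bounded and supported in $Z$. By \eqref{eq4.6}, the second derivatives of $\Phi_j$ are thus bounded on a fixed neighbourhood of $0$, uniformly in $j$. The derivative of the map $y\mapsto y-\Phi_j(P_jy)$ then has norm at most $C\|y\|$. For large $j$, this map is a contraction of the closed ball of radius $2\|\Phi_j(0)\|$ in $\cY$. Its fixed point gives $z_j=(v_j,Y_j,k_j,\omega_j)$ with
\begin{equation*}
\Phi_j(z_j)=0,\qquad\|z_j\|\le C\|\Phi_j(0)\|\to0 .
\end{equation*}
Define $(g_j,K_j)$ by \eqref{eq4.4}. Then \eqref{eq4.3} holds, and (a) follows from $W^{2,p}_{-q}\subset C^1_{-q}$. In particular $g_j$ is complete.

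The equation $\Phi_j=0$ expresses $\Delta_\gamma v$ and $\Delta_\gamma Y$ as smooth functions of position, $(v,Y)$, and the first derivatives of $(v,Y)$. Since $(v_j,Y_j)\in C^{1,1-d/p}_{-q}$, Schauder estimates show that the solution is smooth. Applied on rescaled annuli, they show that its derivatives of order $l$ are $O(r^{-q-l})$. The data are thus asymptotically flat. Off $Z$, the equation depends on $j$ only through $(k_j,\omega_j)$, which tends to zero in $\cF_0$. The interior estimates there are uniform in $j$, and (b) follows by interpolation with (a).

Finally, the Euclidean divergence of the ADM integrand of $g_j$ is $R_{g_j}$ plus quadratic terms, and $R_{g_j}=|K_j|^2-(\tr K_j)^2$ on $\cE_*$. For large $r$ this divergence is $O(r^{-2q-2})$, uniformly in $j$. So the ADM energy differs from the flux through the sphere of radius $r$ by $O(r^{d-2-2q})$, uniformly in $j$. The exponent is negative, and the flux through each fixed sphere converges by (a). This proves (c).
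\end{proof}

\section{The trapped region}\label{section5}

\noindent Write $\theta_j$ for null expansions computed with $(g_j,K_j)$. By Proposition \ref{proposition4.2}(a) and $\tr\sigma_j=0$, a hypersurface with $g$-unit normal $\nu$ has
\begin{equation}\label{eq5.1}
\theta_j=\theta-\sigma_j(\nu,\nu)+o(1)\qquad\text{as }j\to\infty .
\end{equation}
The error is uniform over hypersurfaces with uniformly bounded second fundamental forms. On the level sets of $r$ in $\cE$ it is $o(1)\,r^{-1-q}$, uniformly in $r$.

\subsection{Persistence of the horizon}\label{section5.1}

\begin{lemma}\label{lemma5.1}
For large $j$ there are $\varphi_j\in C^\infty(\Sigma)$, tending smoothly to zero, with the following property. Orient the hypersurfaces
\begin{equation*}
\Sigma_{j,s}:=\{(r,x)\in\cN:\ r=r_0-\varphi_j(x)-s\},\qquad0\le s\le r_0-\tfrac32,
\end{equation*}
towards decreasing $r$. Then $\theta_j=0$ and $\partial_s\theta_j>0$ at $s=0$, and $\theta_j>0$ for $s>0$.
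\end{lemma}

\begin{proof}
The expansion of the graph $r=r_0-\varphi(x)$ defines a $C^1$ map from $\varphi\in C^{2,\alpha}(\Sigma)$ and $C^4$ data near $\Sigma$ into $C^{0,\alpha}(\Sigma)$. For the model data it vanishes at $\varphi=0$. Its linearization in $\varphi$ there is $-\Delta_\Sigma+c_0$, with $c_0>0$ as in Lemma \ref{lemma3.2}(c). There is no first-order term, because $K(\partial_r,\cdot)$ vanishes on $T\Sigma$. This operator is invertible, and the data converge smoothly near $\Sigma$ by Proposition \ref{proposition4.2}(b). The implicit function theorem and elliptic regularity now give $\varphi_j\to0$ with $\theta_j=0$ on $\Sigma_{j,0}$.

Choose $s_0\in(0,1)$ such that $-\partial_r\theta>0$ on $[r_0-s_0,r_0]$ in the model. Smooth convergence gives $\partial_s\theta_j>0$ for $0\le s\le s_0$ and large $j$, so $\theta_j>0$ for $0<s\le s_0$. For $s_0\le s\le r_0-\frac32$, the normals of $\Sigma_{j,s}$ tend uniformly to $-\partial_r$. By \eqref{eq5.1} and Lemma \ref{lemma4.1}(b), $\theta_j$ then converges uniformly to the model expansion at $r=r_0-s$. That expansion has a positive lower bound on this interval.
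\end{proof}

Let $\Omega_j$ be the union of $W'$ with the part of $\cN$ where $r\ge r_0-\varphi_j$. Its boundary is $\Sigma_{j,0}$.

\begin{proposition}\label{proposition5.2}
For large $j$, the trapped region of $(V,g_j,K_j)$ is $\Omega_j$.
\end{proposition}

\begin{proof}
Take $j$ so large that Lemma \ref{lemma5.1} applies, $|\varphi_j|<1/2$, and the following two statements hold.
\begin{itemize}
\item[(1)] The level sets of $r$ in $\cE$ have $\theta_j>0$ for the outward normal.
\item[(2)] Each $g$-geodesic sphere of radius $\delta$ centred in $W_2$ has $\theta_j>0$ for the normal pointing \emph{towards its centre}.
\end{itemize}
Statement (1) holds for large $j$ by \eqref{eq5.1} and Lemmas \ref{lemma3.2}(b) and \ref{lemma4.1}(b). For (2), we use \eqref{eq5.1}, Lemma \ref{lemma4.1}(a), and \eqref{eq3.7} to get
\begin{equation}\label{eq5.2}
\theta_j\ge-C_1+(d-1)\lambda-\sqrt{\rho/2}-o(1)\ge1-o(1),
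\end{equation}
uniformly over all these spheres.

Let $\Omega'$ be a nonempty compact domain with $\theta_j\le0$ on its boundary. Suppose that a hypersurface $S$ meets $\Omega'$ at $x$, and that near $x$ the domain $\Omega'$ does not enter the side of $S$ into which its normal points. Then $x\in\partial\Omega'$, the two normals agree at $x$, and the mean curvature of $\partial\Omega'$ at $x$ is at least that of $S$. So $S$ has $\theta_j\le0$ at $x$. We apply this comparison three times.

First, $\Omega'$ misses $\cE$. Otherwise, the level set through a maximum point of $r$ on $\Omega'\cap\cE$ would contradict (1).

Second, consider the continuous function $D(y)=\dist_g(y,\Omega')$ on the connected set $W_2$. At the points of $\cE$ with $r=2$ we have $D\ge1>\delta$. If $D(y)=\delta$ for some $y\in W_2$, then $\Omega'$ touches the sphere of radius $\delta$ about $y$ without entering the open ball, which contradicts (2). Hence $D>\delta$ throughout $W_2$, and $\Omega'$ misses $W_2$.

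Third, suppose that $\Omega'\not\subset\Omega_j$. Then $s=r_0-\varphi_j-r$ has a positive maximum on $\Omega'\cap\cN$. It is attained at a point with $r>2$, where $s<r_0-\frac32$. The hypersurface $\Sigma_{j,s}$ through this point contradicts Lemma \ref{lemma5.1}. Thus $\Omega'\subset\Omega_j$.
\end{proof}

\subsection{The proofs of Theorem \ref{theorem1.3} and Corollary \ref{corollary1.4}}\label{section5.2}

\begin{proof}[Proof of Theorem \ref{theorem1.3}]
Fix a large $j$, and pull back $(g_j,K_j)$ and $v_j$ by a diffeomorphism, supported in the interior of $\cN$, that takes $\Omega$ to $\Omega_j$. By Proposition \ref{proposition5.2} the trapped region is then $\Omega$, and by Lemma \ref{lemma5.1} its boundary is strictly stable. In case (i) we have $B=0$, so the data are vacuum by \eqref{eq4.3}.

In case (ii), the constant $c$ in \eqref{eq2.2} is negative. Consider the Einstein-scalar system
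\begin{equation}\label{eq5.3}
\tilde G=c\,T_f,\qquad\Box_{\tg}f=0,
\end{equation}
with initial data $(g_j,K_j)$, $f|_V=0$, and $\nabla_wf|_V=|c|^{-1/2}e^{-v_j}B$. Its constraints are $2\mu=c(\nabla_wf)^2$ and $J=0$, which hold by \eqref{eq4.3}. Smooth solutions of these constraints have a smooth globally hyperbolic development $(M,\tg,f)$. This is the standard local existence theorem \cite{CB}, whose proof in wave gauge does not depend on the sign of $c$.

Put $\bg=e^{2f/(n-2)}\tg$. By \eqref{eq2.3}, $G^{f,m}=0$, the $f$-trapped region of $V$ is $\Omega$, and $\Sigma$ is strictly stable. The metric induced by $\bg$ on $V$ is $g_j$, and the second fundamental form differs from $K_j$ only on the compact support of $B$. Hence $V$ is complete and asymptotically flat.

In both cases, as $j\to\infty$ the area of the horizon tends to $r_0^{d-1}\vol(\Sigma,h)$ and the ADM energy tends to $r_1^{d-2}/2$. Since $r_0$ may be chosen arbitrarily large after $h$ and $r_1$ are fixed, the last assertion follows.
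\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary1.4}]
An apparent horizon bounds the $f$-trapped region $\Omega$. Each of its components is outermost within a collar. Indeed, a surface in the outer collar which is homologous to that component and has $\theta_f\le0$ would allow us to enlarge $\Omega$. For $m\in(-\infty,2-n]\cup(0,\infty]$, Theorem \ref{theorem1.1}(i) then gives positive scalar curvature on each component. The unweighted and vacuum cases are included by taking $f=0$.

Conversely, let $\Sigma$ bound a compact manifold, which we may make connected by interior connected sums. Double this manifold along $\Sigma$, let $\Omega$ be one half, and remove an interior point of the other half to obtain $V$. Now apply Theorem \ref{theorem1.3}. In case (i), take the vacuum development of the resulting data, with $f=0$.
\end{proof}

\section{The Penrose theorem for $2-n<m<0$}\label{section6}

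\noindent In this range, \eqref{eq2.3} shows that $f$ acts in the Einstein frame as a scalar field of negative energy. Such fields are well known to be able to halt a cosmological contraction, and the example below is of this type.

\begin{proof}[Proof of Proposition \ref{proposition1.5}]
Let $u(t)\ge1$ be a smooth convex function with $u=1-t$ for $t\le-1$ and $u=1$ for $t\ge1$. On ${\mathbb R}\times{\mathbb R}^{n-1}$ put
\begin{equation*}
\tg=-dt^2+a(t)^2|dx|^2,\qquad a=u^{1/(n-1)},\qquad\mathsf H=\dot a/a .
\end{equation*}
Outside $[-1,1]$ we have $\dot{\mathsf H}\le0$. We can therefore choose $f=f(t)$ such that $\dot f$ has compact support and $|c|\dot f^2\ge(n-2)\dot{\mathsf H}$ everywhere. Let $\bg=e^{2f/(n-2)}\tg$.

By \eqref{eq2.3}, $G^{f,m}=\tilde G+|c|T_f$. With respect to $\tg$ this has the form of a perfect fluid, whose density $\varrho$ and pressure $\mathsf p$ satisfy
\begin{equation*}
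\varrho+\mathsf p=|c|\dot f^2-(n-2)\dot{\mathsf H}\ge0,\qquad
\varrho-\mathsf p=(n-2)\left(\dot{\mathsf H}+(n-1)\mathsf H^2\right)=\frac{n-2}{n-1}\,\frac{\ddot u}{u}\ge0 .
\end{equation*}
Hence the $m$-Bakry--\'Emery dominant energy condition holds. In particular, $\ric^{f,m}(\ell,\ell)\ge0$ for all null $\ell$.

The sphere $\{t=-1,\ |x|=s\}$ has null expansions $\tilde\theta^\pm=(n-2)\left(\mathsf H\pm1/(as)\right)$. Since $\mathsf H(-1)<0$, both are negative for large $s$, and the sphere is future $f$-trapped.

As $f$ is bounded, $\bg=-d\tau^2+\hat a(\tau)^2|dx|^2$, where $\tau$ ranges over ${\mathbb R}$ and $\hat a$ has a positive lower bound. The level sets of $\tau$ are thus Cauchy surfaces. Along a geodesic $\zeta$ with affine parameter $s$, both $\hat a^2\,dx/ds$ and $\bg(\zeta',\zeta')$ are constant. So $dx/ds$ and $d\tau/ds$ are bounded, and $\zeta$ is complete.
\end{proof}

Because $f$ is bounded, this spacetime is also $f$-complete in the sense of \cite[Definition 2.3]{LOW}. Neither form of the conclusion of the weighted Penrose theorem survives.

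\appendix
\section{Conformal transformations}\label{appendixA}

\noindent For $\tg=e^{-2f/(n-2)}\bg$, the standard formula for the Ricci tensor reads
\begin{equation}\label{eqA.1}
\widetilde{\ric}=\ric+\hess f+\frac{df\otimes df}{n-2}+\frac{\Box f-|df|^2}{n-2}\,\bg .
\end{equation}
Its $\bg$-trace is $R+\frac{2(n-1)}{n-2}\Box f-\frac{n-1}{n-2}|df|^2$, and so
\begin{equation}\label{eqA.2}
\tilde G=\ric+\hess f+\frac{df\otimes df}{n-2}-\frac12\left[R+2\Box f-\frac{n-3}{n-2}|df|^2\right]\bg=G^{f,2-n}.
\end{equation}
By \eqref{eq1.1}, $G^{f,2-n}-G^{f,m}=c\,T_f$. This is the first identity in \eqref{eq2.3}. The area element of a spacelike surface of codimension two is multiplied by $e^{-f}$, and the normalized null normal by $e^{f/(n-2)}$. Since the expansion is the logarithmic derivative of the area element along that normal, the second identity follows.

Now let $\hat g=e^{2v}\gamma$ be Riemannian metrics in dimension $d$. For a symmetric $2$-tensor $\Pi$ we have
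\begin{equation*}
\begin{split}
e^{2v}R_{\hat g}&=R_\gamma-2(d-1)\Delta_\gamma v-(d-1)(d-2)|dv|^2_\gamma,\\
e^{2v}\divergence_{\hat g}\Pi&=\divergence_\gamma\Pi+(d-2)\Pi(\nabla v,\cdot)-(\tr_\gamma\Pi)\,dv .
\end{split}
\end{equation*}
If $\hat\pi=e^{(2-d)v}\Pi$, then $Q_{\hat g}(\hat\pi)=e^{-2dv}Q_\gamma(\Pi)$, and \eqref{eq2.1} becomes
\begin{equation}\label{eqA.3}
\begin{split}
2e^{2v}\hat\mu&=R_\gamma-2(d-1)\Delta_\gamma v-(d-1)(d-2)|dv|^2_\gamma-e^{-2(d-1)v}Q_\gamma(\Pi),\\
e^{dv}\hat J&=\divergence_\gamma\Pi-(\tr_\gamma\Pi)\,dv .
\end{split}
\end{equation}

\end{document}
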